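# Closed geodesics, diastole and area on the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian two-sphere of area $A$ has a closed geodesic of length $L$ with $L^2\le\frac{16}{3}A$. The best previous constant was $32$, and the Calabi–Croke conjecture predicts $2\sqrt3$. We also prove that the diastolic form of that conjecture, which Balacheff and Sabourau established near the Calabi–Croke sphere, is false globally. The method behind the first result also doubles the constant in Berger's antipodal inequality.

## 1. Introduction

Let $M$ be a smooth Riemannian two-sphere, and let $\operatorname{scg}(M)$ be the length of its shortest nonconstant closed geodesic. The Calabi–Croke conjecture [Cr] states that
$$\operatorname{scg}(M)^2\le 2\sqrt3\,\operatorname{area}(M).$$
Equality holds for the singular sphere made of two equilateral triangles. Croke [Cr] proved the inequality with the constant $31^2$. After improvements by Nabutovsky–Rotman [NR] and Sabourau [Sa1], the best known constant has been Rotman's $32$, from 2006 [Ro].

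**Theorem A.** *Every smooth Riemannian two-sphere satisfies*
$$\operatorname{scg}(M)^2\le \tfrac{16}{3}\operatorname{area}(M).$$

The optimal constant in $\operatorname{scg}\le C\sqrt{\operatorname{area}}$ was known to lie between $1.86$ and $5.66$. It now lies between $1.86$ and $2.31$.

The *diastole* $\operatorname{dias}(M)$ is the infimum of $\sup_t\operatorname{mass}(z_t)$ over loops $(z_t)$ of integral one-cycles that generate $\pi_1(\mathcal Z_1(M;\mathbb Z),0)$. It satisfies $\operatorname{scg}\le\operatorname{dias}\le C\sqrt{\operatorname{area}}$; see [BS]. Balacheff [Ba] and Sabourau [Sa2] proved the stronger inequality $\operatorname{dias}^2\le2\sqrt3\operatorname{area}$ near the Calabi–Croke sphere. Balacheff raised the question whether it holds for all metrics. It does not.

**Theorem B.** *Over all smooth Riemannian two-spheres,*
$$\sup\frac{\operatorname{dias}(M)^2}{\operatorname{area}(M)}\ \ge\ \frac{10\pi}{9}=3.490\ldots\ >\ 2\sqrt3=3.464\ldots$$
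*The same holds for the first Almgren–Pitts width with $\mathbb Z/2$ coefficients.*

We do not settle the Calabi–Croke conjecture for closed geodesics. Theorem B shows that it cannot be proved by bounding the diastole, as its local versions were.

Berger [Ber] proved that $\operatorname{area}(M)\ge\frac12\min_x d(x,\sigma x)^2$ for every smooth fixed-point-free involution $\sigma$. The optimal constant is expected to be $4/\pi$; see [DH] for a recent account.

**Theorem C.** *For every homeomorphism $\sigma$ of a smooth Riemannian two-sphere,*
$$\operatorname{area}(M)\ge\min_x d(x,\sigma x)^2.$$

### Method

All three results come from the relation between the mean length of a random curve and the mean number of crossings of two independent copies of it.

For Theorem A we construct random curves on the round sphere that cross essentially at most $8/3$ times on average (§3). A quasiconformal map to $M$ that makes their directions isotropic also makes them short (§4). On the other hand, for a given map that is not too concentrated, the curves can be chosen to have length at least $\operatorname{scg}(M)$. Brouwer's theorem makes the two choices compatible (§5).

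For Theorem B, symmetry forces certain figure-eight curves to cross at least $20/9$ times on average. Duality then gives a metric of small area in which all of them are long (§6). That section is independent of the others.

Several ingredients have classical sources. Tangles are adapted from the tangles and slopes of Robertson and Seymour [RS]. Averaging over circles and Möbius balancing go back to Pu [Pu] and Hersch [He], and are used for planar separators in [ST]. Inequality (4.3) is a form of Behrend's reverse isoperimetric inequality [Beh]. The use of pairs of loops follows Calabi and Cao [CC]. The duality in §6 is that of extremal length.

Throughout, $\mathbb S$ is the unit round sphere, $\ell$ denotes length, and $\mathbf E$ denotes expectation.

## 2. Tangles

A *disc* is a closed Jordan domain $D$. We write $D^c$ for the closure of its complement. Given $L>0$, call $D$ *short* if $\ell(\partial D)<L$. Two discs are *adjacent* if their intersection is an arc of both boundaries.

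**Definition.** A *tangle of order $L$* on $M$ labels each short disc as *small* or *large*, subject to the following conditions.

* **(T1)** If $D$ is short, exactly one of $D$ and $D^c$ is small.
* **(T2)** Any two large discs intersect.
* **(T3)** There is $\eta>0$ such that every short disc of diameter less than $\eta$ is small.
* **(T4)** If $D,Q$ are adjacent small discs and $\ell(\partial D)+\ell(\partial Q)<L$, then $D\cup Q$ is small.

The tangle is *strong* if the union of two adjacent small discs is small whenever it is short.

**Theorem D.** *If $M$ has a tangle of order $L$, then $L^2\le\frac{16}3\operatorname{area}(M)$. If the tangle is strong, then $L^2\le4\operatorname{area}(M)$.*

Theorems A and C follow from Theorem D and the next two propositions.

**Proposition 2.1.** *$M$ has a tangle of order $L=\operatorname{scg}(M)$.*

*Proof.* Orient $M$. A *contraction* of a closed curve is a homotopy to a constant curve along which the supremum of the lengths is less than $L$. We use two standard consequences of Birkhoff's curve shortening and min-max arguments (see [Cr]):

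* Every closed curve of length less than $L$ has a contraction.
* A map $S^2\to M$ obtained by gluing two contractions of the same curve has degree zero.

If either failed, there would be a closed geodesic of length less than $L$.

For $\ell(\gamma)<L$ and $y\notin\gamma$, let $w_\gamma(y)$ be the degree at $y$ of a contraction of $\gamma$, viewed as a map of a disc with boundary $\gamma$. It does not depend on the contraction. It is unchanged by orientation-preserving reparametrization and by cancelling a backtrack. It changes sign when $\gamma$ is reversed.

*Continuity.* If $\gamma'$ is uniformly close to $\gamma$ and $\ell(\gamma')<L$, then $w_{\gamma'}(y)=w_\gamma(y)$. To see this, fix a fine subdivision of the parameter circle. Deform both curves to their inscribed geodesic polygons without increasing length, and then move the vertices of one polygon to those of the other. This homotopy avoids $y$, and the supremum of its lengths is less than $L$.

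*Additivity.* Let $\alpha,\beta$ be loops with a common base point and $\ell(\alpha)+\ell(\beta)<L$. We claim that
$$w_{\alpha\beta}=w_\alpha+w_\beta.\tag{2.1}$$
The difference of the two sides is the degree of a two-cycle, hence a constant $e(\alpha,\beta)$. By continuity, $e$ is locally constant in the uniform topology.

Suppose $e$ is not identically zero. By Arzelà–Ascoli, some pair minimizes total length among pairs with $e\neq0$. This pair is a local minimum of total length, with the common base point free to move. Neither loop is constant, since $e\ne0$. Hence both are geodesic loops, and the four outgoing unit tangent vectors at the base point sum to zero. Four unit vectors in a plane with sum zero form two opposite pairs. So one of $\alpha$, $\alpha\beta$, $\alpha\beta^{-1}$ is a closed geodesic of length less than $L$. This contradiction proves (2.1).

*The labels.* For a short disc with its boundary orientation,
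$$w_{\partial D}=1_D-\kappa(D)$$
for an integer $\kappa(D)$, and $\kappa(D^c)=1-\kappa(D)$. Call $D$ small if $\kappa(D)=0$, and large otherwise. Radial contraction in a sufficiently small geodesic ball does not increase length, which gives (T3). Under the hypotheses of (T4), identity (2.1) and cancellation of the common arc give $\kappa(D\cup Q)=\kappa(D)+\kappa(Q)=0$.

It suffices to check (T1) and (T2) for smooth discs. Indeed, the Riemann map of a short disc $D$ has derivative in the Hardy space $H^1$ [Po, Chapter 6]. So $D$ contains smooth discs whose boundaries converge to $\partial D$ uniformly and in length. By continuity, these eventually have the same $\kappa$ as $D$.

By Grayson's theorem [Gr], the curve shortening flow of a smooth embedded closed curve either shrinks to a point in finite time or subconverges to a closed geodesic. For length less than $L$ only the first case can occur. The value of $\kappa$ is constant along the flow, so (T3) shows that one of the two sides is small. This proves (T1).

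Finally, suppose $D_1,D_2$ are disjoint large smooth discs, and flow both boundaries. By the avoidance principle, the discs remain disjoint until the first extinction time, say that of $\partial D_1$. They also remain large. Just before that time, one side of $\partial D_1$ has diameter less than $\eta$. This side must be $D_1^c$, and it contains $D_2$. This contradicts (T3) and proves (T2). ∎

**Proposition 2.2.** *If $\sigma$ is a homeomorphism of $M$ with $\mu=\min_x d(x,\sigma x)>0$, then $M$ has a strong tangle of order $2\mu$.*

*Proof.* The boundary of a short disc has diameter less than $\mu$, so it is disjoint from its image under $\sigma$. Call $D$ large if $\sigma(\partial D)\subset D$, and small otherwise. Then (T1) and (T3) hold.

If $D$ is large, then $\sigma(D)\not\subset D$ by Brouwer's theorem, so $\sigma(D^c)\subset D$. Any short disc $D'$ disjoint from $D$ therefore has $\sigma(\partial D')\subset D$ and is small. This proves (T2).

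Let $D,Q$ be adjacent small discs with short union, and put $\Theta=\partial D\cup\partial Q$. Any two points of $\Theta$ lie on one of its three cycles, so $\operatorname{diam}\Theta<\mu$. Thus $\sigma\Theta$ lies in a single component of $M\setminus\Theta$. This component is not the interior of $D$ or of $Q$. Hence $D\cup Q$ is small. ∎

## 3. Random curves with few crossings

This section takes place on $\mathbb S$. We write $B(v,s)$ for the closed cap with centre $v$ and radius $s$.

### Test curves

Fix a *pole* $v\in\mathbb S$, with polar coordinates $(\rho,\theta)$. Fix also a radius $r\in[\frac18,\pi-\frac18]$ and a *mesh* $(n,h)$, where $n\ge100$ is an integer and $0<h\le\frac1{100}$.

Choose $a\in(r-h,r)$ and $b\in\mathbb R/2\pi\mathbb Z$ independently and uniformly. The meridians $\theta=b+2\pi t/n$ divide the sphere into $n$ open *columns*. Define *cells* $Q_1,\dots,Q_n$ and discs $D_0,\dots,D_n$ by
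$$Q_t=\Big\{a\le\rho\le a+h,\ \ b+\tfrac{2\pi(t-1)}n\le\theta\le b+\tfrac{2\pi t}n\Big\},\qquad D_t=B(v,a)\cup Q_1\cup\dots\cup Q_t .$$
Then $D_0=B(v,a)$, $D_n=B(v,a+h)$, and $D_{t-1}$ is adjacent to $Q_t$.

The *test curves* are
$$\partial D_t,\qquad \partial Q_t,\qquad \partial D_{t-1}+\partial Q_t .$$
In the last one, shared arcs are counted twice. The first two kinds are called *simple*. When $\partial Q_t$ occurs in a test curve, $Q_t$ is called its *pivot*. A *random test curve* is any Borel choice of one test curve for each $(a,b)$.

A test curve lies in the band $\{|\rho-r|\le h\}$, has length at most $7$, and consists of at most eight circular arcs. Let $\#(\Gamma,\Gamma')$ be the number of transverse intersections of two test curves, summed over pairs of open arcs. We always have $\#(\Gamma,\Gamma')\le128$.

Consider two poles $v'\ne\pm v$, and let $H^\pm$ be the closed hemispheres bounded by the great circle through them. The map $(\rho,\rho')$ is injective on each $H^\pm$. By compactness, there is a function $\omega(s)$, tending to $0$ with $s$, that bounds the diameter of every set
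$$H^\pm\cap\{|\rho-c|\le s,\ |\rho'-c'|\le s\}.$$

**Lemma 3.1.** *Let $\Gamma,\Gamma'$ be independent random test curves with data $(v,r,n,h)$ and $(v',r',n',h')$, where $v'\ne\pm v$. Suppose that, for some $\tau<1$,*
$$n\,\omega(h)\le\tau,\qquad n'\omega(h')\le\tau,\qquad h'+1/n'\le\tau h .$$
*Then the following holds outside an event of probability at most $C\tau$, where $C$ is an absolute constant. Unless $\Gamma$ has a pivot meeting the great circle through $v$ and $v'$, we have $\#(\Gamma,\Gamma')\le4$. This bound improves to $2$ if $\Gamma$ is simple, or if its pivot misses the band of $\Gamma'$.*

*Proof.* Let $Z,Z'$ be the two bands. Consider three conditions.

1. Each of the sets $Z\cap Z'\cap H^\pm$ lies in a single column of $\Gamma$.
2. Each of the four sets $\{\rho=c\}\cap Z'\cap H^\pm$, with $c\in\{a,a+h\}$, lies in a single column of $\Gamma'$.
3. The pivot of $\Gamma'$, if there is one, misses the parallels $\rho=a$ and $\rho=a+h$.

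Each band stays at distance at least $1/10$ from its pole and the antipode of its pole. Since $b$ is uniform, (1) fails with probability $O(n\omega(h))$. Conditioning on $a$ and using $b'$, we see that (2) fails with probability $O(n'\omega(h'))$. Conditioning on $\Gamma'$ and using $a$, we see that (3) fails with probability $O((h'+1/n')/h)$.

Assume all three conditions. Write $\Gamma=\partial D+\partial Q$ and $\Gamma'=\partial D'+\partial Q'$, where some terms may be absent. By (1), the meridian arcs of $\Gamma$ miss $\Gamma'$. By (3), $\partial Q'$ then misses $\Gamma$.

Within a column of $\Gamma'$, the curve $\partial D'$ is a single arc on which $\rho'$ is constant. By (2) and the injectivity of $(\rho,\rho')$, each of the two parallels of $\Gamma$ therefore meets $\partial D'$ at most once in each hemisphere.

By (1), all intersections in a given hemisphere lie in one column of $\Gamma$. In that column, $\partial D$ consists of one parallel arc and $\partial Q$ of at most two. Hence $\#(\partial D,\partial D')\le2$. If $Q$ misses the great circle, it lies in one open hemisphere, and $\#(\partial Q,\partial D')\le2$. The last number is zero if $Q$ misses $Z'$. ∎

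### Choosing the poles

Let $\mathcal R$ be the set of $1$-Lipschitz functions $r:\mathbb S\to[\frac18,\pi-\frac18]$ with $r(-v)=\pi-r(v)$. It is compact in the uniform norm.

**Lemma 3.2.** *Let $r\in\mathcal R$ and $k\ge2$. There are $3k$ poles, no three on a great circle, divided into three classes of size $k$, with the following property. If three of the circles $\partial B(v,r(v))$ have a common point, then their poles are in the same class.*

*Proof.* For $p\in\mathbb S$, let $V_p=\{v: d(v,p)=r(v)\}$. This set is closed, is invariant under $v\mapsto-v$, and does not contain $p$. For $p\neq q$, the intersection $V_p\cap V_q$ lies in the great circle equidistant from $p$ and $q$.

Two such sets cannot cover $\mathbb S$. If they did, by connectedness one of them would contain an open hemisphere bounded by that great circle. By symmetry and closedness it would be all of $\mathbb S$.

If there are three distinct points $p_1,p_2,p_3$ with $V_{p_c}$ of positive area, put $U_c=V_{p_c}$. Otherwise, let $U_1=U_2=U_3$ be the complement of the at most two sets $V_p$ of positive area. This is a nonempty open set. In both cases, choose the poles of class $c$ independently and uniformly in $U_c$.

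Almost surely no three poles lie on a great circle, so any two of the circles meet in at most two points. Condition on two circles, and let $p$ be a common point. A third circle, of class $c$, passes through $p$ with positive probability only if we are in the first case and $p=p_c$. Applying this to each member of each triple proves the lemma. ∎

Fix $\varepsilon\in(0,1)$. We will take $k$ large and $\tau$ small in terms of $\varepsilon$.

Call a set $J$ of poles given by Lemma 3.2 a *system*, and write $r_J$ for the function it was chosen for. By compactness there is $\delta_J>0$ such that the annuli
$$A_v=\{x:|d(x,v)-r_J(v)|\le2\delta_J\},\qquad v\in J,$$
have the following property:

$(*)$ A set of diameter at most $\delta_J$ either meets at most two of these annuli, or meets only annuli of one class.

Choose finitely many systems so that the balls $\{\|r-r_J\|_\infty<\delta_J\}$ cover $\mathcal R$. Order the disjoint union of these systems so that each system is an interval. Choose one function $\omega$ that works for all pairs of these poles that are neither equal nor antipodal.

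Now assign a mesh to each pole $v$ in turn. Take $n_v$ large and then $h_v$ small, so that:

* all cells have diameter at most $\min_J\delta_J$;
* each cell meets at most one of the finitely many great circles through $v$ and a pole different from $\pm v$;
* $n_v\,\omega(h_v)\le\tau$, and $h_v+1/n_v\le\tau h_u$ for every earlier pole $u$.

**Definition.** A *web* consists of one of the chosen systems $J$, a function $r\in\mathcal R$ with $\|r-r_J\|_\infty<\delta_J$, and, for each $v\in J$, a random test curve with data $(v,r(v),n_v,h_v)$. We sample a web by choosing $v\in J$ uniformly and then sampling its test curve. The web is *simple* if it uses only simple test curves.

**Proposition 3.3.** *For $k$ large and $\tau$ small, independent samples $\Gamma,\Gamma'$ of any two webs satisfy*
$$\mathbf E\,\#(\Gamma,\Gamma')\le\tfrac83+\varepsilon .$$
*If both webs are simple, then $\mathbf E\,\#(\Gamma,\Gamma')\le2+\varepsilon$. The two webs may be equal.*

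*Proof.* Sample all $3k$ test curves of each web independently. We average over the $9k^2$ pairs consisting of one curve from each web. In each pair, let $v$ be the earlier pole and $v'$ the later one.

Call the pair *exceptional* if $v'=\pm v$, or if the pivot at $v$ meets the great circle through $v$ and $v'$. For a given curve at $v$, all such $v'$ lie on one great circle, so there are at most two of them. Hence there are at most $12k$ exceptional pairs.

Call a non-exceptional pair a *hit* if the pivot at $v$ meets $A_{v'}$. Note that $A_{v'}$ contains the band of the curve at $v'$. We count hits in two cases.

* The systems are different. Then one precedes the other. By $(*)$, each of the at most $3k$ earlier pivots gives at most $k$ hits.
* The systems are equal. The pivot at $v$ lies in $A_v$. By $(*)$, it gives either at most one hit, or only hits within the class of $v$.

In both cases there are at most $3k^2+6k$ hits. Lemma 3.1 gives
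$$\mathbf E\,\#(\Gamma,\Gamma')\le2+2\,\frac{3k^2+6k}{9k^2}+128\Big(\frac{12k}{9k^2}+C\tau\Big).$$
For simple webs the second term is absent. ∎

From now on, the systems and meshes are fixed so that Proposition 3.3 holds.

## 4. Making webs short

Identify $M$ conformally with $\mathbb S$. For a web $W$ and a homeomorphism $f:\mathbb S\to M$, put
$$\ell_W(f)=\mathbf E\,\ell_M(f\Gamma)\in[0,\infty].$$
By Fatou's lemma, $\ell_W$ is lower semicontinuous in the uniform topology.

Let $\mathcal N_K$ be the set of $K$-quasiconformal homeomorphisms of $\mathbb S$ fixing three given points. We use the following standard facts; see [AB] and [AIM, Chapters 3 and 5].

* The set $\mathcal N_K$ is compact in the uniform topology and closed under inversion.
* A measurable conformal structure of dilatation at most $K$ is carried to the standard structure by a unique element of $\mathcal N_K$.
* If such structures converge almost everywhere, the corresponding maps converge uniformly.
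* Quasiconformal maps are absolutely continuous on almost every coordinate line and satisfy the change of variables formula.

**Proposition 4.1.** *There is $K$, depending only on $\varepsilon$ and the meshes, with the following property. Let $W_1,\dots,W_s$ be webs, and let $\Delta$ be the simplex of probability vectors in $\mathbb R^s$. Put $N=2$ if all the webs are simple, and $N=8/3$ otherwise. Then there is a continuous map $\lambda\mapsto\varphi_\lambda$ from $\Delta$ to $\mathcal N_K$ such that, for every Möbius transformation $T$,*
$$\sum_i\lambda_i\,\ell_{W_i}(T\varphi_\lambda)\le\sqrt{(2N+60\varepsilon)\operatorname{area}(M)} .$$

*Proof.* **Densities.** Consider a random test curve. For $u\in\{\rho,\theta\}$, let $\mu_u(x)\in\{0,1,2\}$ be the number of its open arcs that contain $x$ and on which $u$ is constant. Define
$$m_\rho(x)=\frac1h\sum_{j=0}^1\mathbf E\big[\mu_\rho(x)\mid a=\rho(x)-jh\big],\qquad 
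m_\theta(x)=\frac1{2\pi}\sum_{t=1}^n\mathbf E\big[\mu_\theta(x)\mid b=\theta(x)-\tfrac{2\pi t}n\big].$$
Here conditioning means fixing one of $a,b$ and integrating over the other. Terms with $a\notin(r-h,r)$ are zero. The two vector fields $m_u\nabla^\perp u$ are Borel, and are bounded in terms of the mesh alone.

Let $\Gamma$ be sampled from $W_i$ with probability $\lambda_i$. Collect the two vector fields for every pole of every $W_i$, multiplied by $\lambda_i/3k$. This gives a finite family $(X_\alpha)$ with $\sum|X_\alpha|\le\Lambda$, where $\Lambda$ depends only on the meshes. By the coarea formula,
$$\mathbf E\int_\Gamma\Psi(x,\dot x)=\int_{\mathbb S}\sum_\alpha\Psi(x,X_\alpha(x))\,dA\tag{4.1}$$
for every nonnegative Borel function $\Psi$ that is even and $1$-homogeneous in its second variable.

For a fixed circular arc $c$, the one-dimensional area formula applied to $\rho|_c$ and $\theta|_c$ gives
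$$\mathbf E\,\#(\Gamma,c)=\int_c\sum_\alpha|X_\alpha\wedge\dot c| .$$
Average this over the arcs of an independent copy $\Gamma'$ of $\Gamma$. By (4.1) and Proposition 3.3,
$$\int_{\mathbb S}\sum_{\alpha,\beta}|X_\alpha\wedge X_\beta|\,dA=\mathbf E\,\#(\Gamma,\Gamma')\le N+\varepsilon .\tag{4.2}$$
Also $\int\sum|X_\alpha|\,dA\le7$, by (4.1).

**The isotropic conformal structure.** On $T_x\mathbb S$, let $\nu_x$ be the sum of the Dirac masses at the vectors $X_\alpha(x)$ and $\varepsilon$ times the uniform probability measure on the unit circle. Among inner products $q$ on $T_x\mathbb S$ with the round area form, minimize
$$\int|X|_q\,d\nu_x(X).$$

These inner products form a hyperbolic plane. Along one of its geodesics, $|X|_q$ has the form $(e^tX_1^2+e^{-t}X_2^2)^{1/2}$, which is strictly convex in $t$ when $X\ne0$. If $q$ has dilatation $K'$, the integral is at least $\frac{2\varepsilon}\pi\sqrt{K'}$. At the round inner product it is at most $\Lambda+\varepsilon$. So there is a unique minimizer $q_x$, and its dilatation is at most
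$$K=\Big(\frac{\pi(\Lambda+\varepsilon)}{2\varepsilon}\Big)^2 .$$

By uniqueness, $q_x$ depends continuously on the vectors $X_\alpha(x)$. It is therefore measurable in $x$ and, for each $x$, continuous in $\lambda$. Let $\varphi_\lambda\in\mathcal N_K$ carry this conformal structure to the standard one. Then $\varphi_\lambda$ is continuous in $\lambda$.

Let $P(x)$ be the minimum value. For any $q_x$-unit vector $e$, differentiate along the geodesic that stretches $e$ and contracts its orthogonal direction. This gives
$$\int\frac{|X\wedge e|^2}{|X|_{q_x}}\,d\nu_x(X)=\frac{P(x)}2,$$
where zero vectors are omitted. Since $|X\wedge e|\le|X|_{q_x}$, it follows that $\int|X\wedge e|\,d\nu_x\ge P(x)/2$. Integrating once more,
$$P(x)^2\le2\iint|X\wedge Y|\,d\nu_x(X)\,d\nu_x(Y).\tag{4.3}$$
Together with (4.2), this yields
$$\int_{\mathbb S}P^2\,dA\le2\,(N+\varepsilon+14\varepsilon+4\pi\varepsilon^2)\le2N+60\varepsilon .$$

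**Length.** The map $f=T\varphi_\lambda$ is conformal from $q$ to the metric of $M$. So $|df(X)|_M=\sqrt{\operatorname{Jac}f}\,|X|_q$ almost everywhere. By (4.1) and Cauchy–Schwarz,
$$\mathbf E\,\ell_M(f\Gamma)\le\int_{\mathbb S}P\sqrt{\operatorname{Jac}f}\,dA\le\sqrt{(2N+60\varepsilon)\operatorname{area}(M)} .\qquad∎$$

## 5. Proof of Theorem D

Fix a tangle of order $L$ on $M$. Call a homeomorphism $f:\mathbb S\to M$ *balanced* if there is no large disc whose preimage lies in an open cap of radius $1/4$.

**Lemma 5.1.** *If $f$ is balanced, there is a web $W$ with $\ell_W(f)\ge L$. If the tangle is strong, $W$ can be chosen simple.*

*Proof.* Call a disc in $\mathbb S$ small or large if its image under $f$ is. Define
$$R(v)=\min\Big\{\pi,\ \inf\{d(v,w)+s : B(w,s)\text{ is large}\}\Big\}.$$
This function is $1$-Lipschitz. It is at least $1/4$, because $f$ is balanced. Two large caps $B(w,s)$ and $B(w',s')$ intersect, so $s+s'\ge d(w,w')$. Hence $R(v)+R(-v)\ge\pi$. It follows that
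$$r(v)=\tfrac12\big(R(v)+\pi-R(-v)\big)$$
belongs to $\mathcal R$ and satisfies $r\le R$. Thus a large cap $B(v,s)$ has $s\ge r(v)$. By taking complements, a small cap $B(v,s)$ has $s\le r(v)$.

Choose a system $J$ with $\|r-r_J\|_\infty<\delta_J$. Fix $v\in J$ and parameters $(a,b)$. Since $a<r(v)<a+h$, the disc $D_0$ is not large and the disc $D_n$ is not small. No cell is large, because $f$ is balanced.

Suppose the images of all test curves had length less than $L$. Then $D_0$ and all cells would be small. By (T4), each of $D_1,\dots,D_n$ would be small, a contradiction. For a strong tangle, the same argument needs only the simple test curves.

So for each $(a,b)$ we can choose the first test curve, in a fixed enumeration, whose image has length at least $L$. In the strong case we choose among the simple ones. The choice is Borel because length is lower semicontinuous. ∎

If the tangle is strong, use only simple webs below and put $N=2$. Otherwise put $N=8/3$. Let $K$ be given by Proposition 4.1. It is important that $K$ does not depend on the webs.

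**A compact set of maps.** For $x$ in the open unit ball of $\mathbb R^3$, let $T_x$ be the Möbius transformation of $\mathbb S$ induced by the hyperbolic translation taking $x$ to $0$ along the geodesic through them. For $x\ne0$ write $\xi=x/|x|$. As $|x|\to1$, the map $T_x$ sends the complement of the cap of any fixed radius about $\xi$ into an arbitrarily small neighbourhood of $-\xi$.

The inverses of the maps in $\mathcal N_K$ are equicontinuous. By (T3), we can therefore fix $R_0<1$ with the following property. If $|x|=R_0$ and $\varphi\in\mathcal N_K$, then $T_x\varphi$ maps the complement of $B(\varphi^{-1}\xi,\frac14)$ into the interior of a small disc. By (T1) and (T2),
$$(T_x\varphi)^{-1}(D)\ \text{ meets }\ B(\varphi^{-1}\xi,\tfrac14)\quad\text{for every large disc }D,\text{ when }|x|=R_0.\tag{5.1}$$

Put $\mathbb B=\{|x|\le R_0\}$ and
$$\mathcal Q=\{T_x\varphi: x\in\mathbb B,\ \varphi\in\mathcal N_K\}.$$
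This is a compact set of homeomorphisms. By Lemma 5.1, it is covered by open sets of two kinds:

* the sets $\{f:\ell_W(f)>L-\varepsilon\}$, where $W$ is a web;
* the sets $\{f: f^{-1}(D)\text{ lies in an open cap of radius }\frac14\}$, where $D\subset M$ is a large disc.

Take a finite subcover, given by webs $W_1,\dots,W_s$ and large discs $Y_1,\dots,Y_{s'}$. Take a subordinate partition of unity $\psi_1,\dots,\psi_s,\chi_1,\dots,\chi_{s'}$. We may assume $s\ge1$, by adding a web with zero weight if necessary.

Choose points $y_j\in Y_j$ and define the continuous map
$$z(f)=\sum_j\chi_j(f)\,f^{-1}(y_j)\in\mathbb R^3 .$$
The sets $f^{-1}(Y_j)$ with $\chi_j(f)>0$ have diameter less than $1/2$, and they intersect pairwise by (T2). So the corresponding unit vectors $f^{-1}(y_j)$ make pairwise angles less than $1$. Hence
$$z(f)=0\quad\Longrightarrow\quad\chi_j(f)=0\text{ for all }j.\tag{5.2}$$
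If $f=T_x\varphi$ with $|x|=R_0$, then by (5.1) these vectors are within angle $3/4$ of $\varphi^{-1}\xi$. In that case
$$\langle z(f),\varphi^{-1}\xi\rangle\ge0.\tag{5.3}$$

**The fixed point.** Let $\varphi_\lambda$ be given by Proposition 4.1 for $W_1,\dots,W_s$. Extend it to $\mathbb R^3$ by $\varphi_\lambda(ty)=t\varphi_\lambda(y)$ for $t\ge0$. Let $\Pi:\mathbb R^3\to\mathbb B$ be the nearest-point projection, and let $e_1$ be the first vertex of $\Delta$. Writing $f=T_x\varphi_\lambda$, define a continuous self-map of $\Delta\times\mathbb B$ by
$$(\lambda,x)\longmapsto\Big(\big(\psi_i(f)\big)_i+\sum_j\chi_j(f)\,e_1,\ \ \Pi\big(x+\varphi_\lambda(-z(f))\big)\Big).$$
By Brouwer's theorem, it has a fixed point $(\lambda,x)$.

Suppose $z(f)\neq0$ at this point. Then $|x|=R_0$, and $\varphi_\lambda(-z(f))$ is a positive multiple of $\xi$. So $z(f)$ is a negative multiple of $\varphi_\lambda^{-1}\xi$, contradicting (5.3).

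Thus $z(f)=0$, and (5.2) gives $\lambda_i=\psi_i(f)$ for all $i$. In particular, $\ell_{W_i}(f)>L-\varepsilon$ whenever $\lambda_i>0$. By Proposition 4.1,
$$L-\varepsilon\le\sum_i\lambda_i\,\ell_{W_i}(f)\le\sqrt{(2N+60\varepsilon)\operatorname{area}(M)} .$$
Letting $\varepsilon\to0$ proves Theorem D, and hence Theorems A and C. ∎

## 6. Proof of Theorem B

Mark five points on $\mathbb S$: the north and south poles, and three equally spaced points on the equator. Call this set $\mathcal P$. Let $G\subset O(3)$ be its symmetry group, which has order $12$.

A *figure-eight* is a union of two piecewise smooth Jordan curves, its *lobes*, with exactly one common point. Its complement has three simply connected *faces*. Let $\mathcal F$ be the set of figure-eights in $\mathbb S\setminus\mathcal P$ whose faces contain $2$, $2$ and $1$ marked points, in any order.

The *singleton* of $E\in\mathcal F$ is the marked point that is alone in its face. In each of the other two faces, join the two marked points by an arc. The *class* of $E$ is the unordered pair of isotopy classes of these arcs relative to $\mathcal P$. The class determines the singleton.

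### Symmetry forces crossings

**Lemma 6.1.** *Let $E,E'\in\mathcal F$ be in general position. Then $\#(E\cap E')\ge2$. If they have the same singleton and different classes, then $\#(E\cap E')\ge4$.*

*Proof.* Each lobe of $E$ crosses each lobe of $E'$ an even number of times. If $E$ and $E'$ were disjoint, a face of $E$ and a face of $E'$ would together cover the sphere. This is impossible, since they contain at most four marked points.

Suppose there are exactly two crossings and a common singleton $p$. We show that the classes agree. The crossings lie on lobes $\alpha\subset E$ and $\alpha'\subset E'$. Let $U$ and $U'$ be the faces bounded by the remaining lobes of $E$ and $E'$.

The connected set $E'$ misses $\partial U$ and has a point outside $\overline U$. So $U$ lies in a face of $E'$. Likewise, $U'$ lies in a face of $E$. If $U$ and $U'$ met, they would therefore be equal, which is impossible because their boundaries are disjoint. So they are disjoint, and we may assume $p\notin U$.

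Then $U$ contains two marked points $y_1,y_2$. An arc joining them in $U$ avoids both figure-eights. It remains to find such an arc for the remaining pair $y_3,y_4$. If these lie in $U'$, an arc in $U'$ works.

Otherwise $p\in U'$. Then $\alpha$ separates $p$ from $\{y_3,y_4\}$, and $\alpha'$ separates $\{y_1,y_2\}$ from $\{y_3,y_4\}$. So $y_3,y_4$ lie in the same one of the four components of $\mathbb S\setminus(\alpha\cup\alpha')$, and this component $V$ contains no other marked point. The connected sets $\overline U\setminus\alpha$ and $\overline{U'}\setminus\alpha'$ avoid $\alpha\cup\alpha'$, and they contain $y_1$ and $p$ respectively. So they miss $V$. An arc from $y_3$ to $y_4$ in $V$ therefore avoids both figure-eights. ∎

**Lemma 6.2.** *Consider a class with singleton $p$. Its orbit under the stabilizer of $p$ in $G$ has at least three elements if $p$ is a pole, and at least two otherwise.*

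*Proof.* If $p$ is a pole, the rotation of order three cyclically permutes the three pairings of the other four points.

Let $p$ be equatorial, and let $c,c'$ be the other equatorial points. Suppose the class is fixed by the reflection $\sigma_1$ in the equator and by the reflection $\sigma_2$ in the great circle through $p$ and the poles. Invariance under $\sigma_1$ forces one arc to join $c$ to $c'$, and the other to join the poles.

The group $G$ preserves the complete conformal hyperbolic metric on $\mathbb S\setminus\mathcal P$. The two arcs have unique geodesic representatives in this metric, and these are disjoint.

The reflection $\sigma_1$ preserves the first geodesic and each of its ends. Being an involution, it fixes that geodesic pointwise. So this geodesic is the equatorial arc from $c$ to $c'$ that avoids $p$. In the same way, $\sigma_2$ fixes the second geodesic pointwise, so that geodesic is the meridian opposite to $p$. Both pass through $-p$, a contradiction. ∎

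**Corollary 6.3.** *Let $E,E'$ be independent, identically distributed random elements of $\mathcal F$, almost surely in general position. If the distribution of their class is $G$-invariant, then $\mathbf E\,\#(E\cap E')\ge20/9$.*

*Proof.* Let $t_p$ be the probability that the singleton is $p$. By Lemma 6.2, given that the singleton is $p$, each class has probability at most $1/3$ if $p$ is a pole, and at most $1/2$ otherwise. So the probability of equal singletons and different classes is at least
$$\frac23\sum_{\text{poles}}t_p^2+\frac12\sum_{\text{equator}}t_p^2\ \ge\ \frac1{2\cdot\frac32+3\cdot2}=\frac19,$$
by Cauchy–Schwarz. Lemma 6.1 gives $\mathbf E\,\#(E\cap E')\ge2+\frac29$. ∎

### The metric

For $p\in\mathcal P$, let $O_p$ be the round cap of radius $1/2$ about $p$. These five caps are disjoint.

**Proposition 6.4.** *For every $A>\frac9{10\pi}$, there is a smooth metric $g$ on $\mathbb S$ of area less than $A$ such that:*

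1. *every $E\in\mathcal F$ has length at least $1$;*
2. *each $p\in\mathcal P$ has distance at least $2$ from $\mathbb S\setminus O_p$.*

*Proof.* Fix a small $\eta>0$. Let $\mathcal F_\eta$ consist of the members of $\mathcal F$ at round distance more than $\eta$ from $\mathcal P$.

Let $\vartheta=R\circ\sigma$ be a random isometry, where $\sigma$ is uniform in $G$ and $R$ is an independent random rotation. We take $R$ to have a continuous density on $SO(3)$, supported on rotations of angle less than $\eta$. For $E\in\mathcal F_\eta$, the figure-eight $\vartheta E$ belongs to $\mathcal F$ and has the class of $\sigma E$.

Orient the lobes of $E$. The group $SO(3)$ acts simply transitively on the unit tangent bundle of $\mathbb S$. Hence the expected arclength measure of the tangent lift of $\vartheta E$ has a continuous density $n_E(x,\theta)$, where $\theta$ is the angle in the fibre. Put
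$$F_E(x)=\int n_E(x,\theta)\,d\theta .$$

For a fixed piecewise smooth curve $c$ with direction $\theta_c$, Poincaré's kinematic formula gives
$$\mathbf E\,\#(\vartheta E\cap c)=\int_c\int n_E(x,\theta)\,|\sin(\theta-\theta_c)|\,d\theta\,ds .\tag{6.1}$$
This is the area formula for the following map. To a point of $\sigma E$ and a unit vector based on $c$, assign the rotation taking the tangent of $\sigma E$ at that point to that vector. Its Jacobian is $|\sin(\theta-\theta_c)|$. By Sard's theorem, $\vartheta E$ and $c$ are almost surely in general position.

Consider a finite convex combination $F=\sum c_iF_{E_i}$ with $E_i\in\mathcal F_\eta$, and put $n=\sum c_in_{E_i}$. Choose $E_i$ with probability $c_i$ and apply $\vartheta$. The resulting random figure-eight satisfies the hypotheses of Corollary 6.3. Averaging (6.1), we obtain
$$\frac{20}9\le\int_{\mathbb S}\iint n(x,\theta)\,n(x,\theta')\,|\sin(\theta-\theta')|\,d\theta\,d\theta'\,dA\le\frac2\pi\int_{\mathbb S}F^2\,dA .$$
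The second inequality follows from the Fourier expansion
$$|\sin t|=\frac2\pi-\frac4\pi\sum_{j\ge1}\frac{\cos2jt}{4j^2-1},$$
whose nonconstant terms have negative coefficients.

Let $F_*\ge0$ be the element of least norm in the closed convex hull of $\{F_E:E\in\mathcal F_\eta\}$ in $L^2(\mathbb S)$. Then
$$\|F_*\|_2^2\ge\frac{10\pi}9,\qquad\langle F_*,F_E\rangle\ge\|F_*\|_2^2\quad\text{for all }E\in\mathcal F_\eta .$$
The function $u(x)=\mathbf E\,F_*(\vartheta x)/\|F_*\|_2^2$ is continuous and nonnegative. It satisfies
$$\|u\|_2^2\le\frac9{10\pi},\qquad\int_Eu\,ds=\frac{\langle F_*,F_E\rangle}{\|F_*\|_2^2}\ge1\quad\text{for all }E\in\mathcal F_\eta .$$

Next define
$$w(x)=\frac{2}{d(x,\mathcal P)\,\log\frac1{2\eta}}\quad\text{when }\eta\le d(x,\mathcal P)\le\tfrac12,$$
and $w=0$ elsewhere. Then $\|w\|_2\to0$ as $\eta\to0$. Along any path from $B(p,\eta)$ to $\mathbb S\setminus O_p$, we have $\int w\,ds\ge2$. Every member of $\mathcal F\setminus\mathcal F_\eta$ contains such a path, because a figure-eight inside $O_p$ has a face with at least four marked points.

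For $\eta$ small, choose a smooth positive function $\phi\ge u+w$ with $\|\phi\|_2^2<A$. The metric $g=\phi^2g_{\mathbb S}$ has the required properties. ∎

### The lower bound for sweepouts

**Proposition 6.5.** *Let $g$ satisfy (1) and (2) of Proposition 6.4. Along any $L^1$-continuous path of sets of finite perimeter from a set to its complement, the supremum of the perimeters is at least $1$.*

*Proof.* All lengths, radii and areas in this proof refer to $g$.

Call a set $\Omega$ *regular* if its boundary is a finite disjoint union of piecewise smooth Jordan curves avoiding $\mathcal P$. For such a curve $\gamma$, let $m(\gamma)$ be the side containing at most two marked points. The function
$$1_\Omega+\sum_{\gamma\subset\partial\Omega}1_{m(\gamma)}\pmod 2$$
is constant off $\partial\Omega$. Call its value $\chi(\Omega)$. Passing to the complement changes $\chi$.

Suppose there is a path as in the statement with all perimeters at most $1-\varepsilon$, where $\varepsilon\in(0,1)$. Choose $s<\varepsilon/100$ so that $3s$ is less than the injectivity radius and all geodesic circles of radius at most $3s$ have length at most $20s$.

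**Step 1.** *If two regular sets $\Omega,\Omega'$ of perimeter at most $1-\varepsilon/2$ agree outside a ball of radius $2s$, then $\chi(\Omega)=\chi(\Omega')$.*

Take a concentric ball $B$ of radius between $2s$ and $3s$, whose boundary avoids $\mathcal P$ and is in general position with $\partial\Omega$. The boundary components that miss $B$ are common to $\Omega$ and $\Omega'$. It therefore suffices to find a nonempty open set outside $B$ that misses $m(\gamma)$ for every component $\gamma$ of $\partial\Omega$ or $\partial\Omega'$ that meets $B$.

If $B$ contains a marked point $p$, then by (2) the ball and all these components lie in $O_p$. The set $\mathbb S\setminus O_p$ works.

Suppose $B$ contains no marked point. Each arc of $\partial\Omega$ outside $B$ with ends on $\partial B$ divides $\mathbb S\setminus B$ into two regions. Call the one with at most two marked points its *pocket*. Two pockets cannot cover $\mathcal P$, so any two are nested or disjoint.

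If the maximal pockets together contain at most two marked points, remove their closures from $\mathbb S\setminus B$. What remains is connected, contains at least three marked points, and misses every boundary component that meets $B$. It is the required open set.

We show that the remaining case is impossible. Suppose the maximal pockets contain at least three marked points in total, and discard those that contain none.

* If one pocket contains two marked points, take it and any other pocket. Close each of their two arcs by two radii of $B$.
* Otherwise, there are at least three pockets with one marked point each. Take three that are consecutive along $\partial B$. Join the arcs of the first two by the arc of $\partial B$ between them. Close the resulting arc by two radii, and do the same with the arc of the third pocket.

In both cases we obtain a member of $\mathcal F$ of length at most $1-\varepsilon/2+32s<1$. This contradicts (1).

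**Step 2.** *There is $\delta>0$ with the following property. Let $\Omega,\Omega'$ be smooth regular sets with transverse boundaries and perimeters at most $1-3\varepsilon/4$. If $\operatorname{area}(\Omega\triangle\Omega')<\delta$, then $\chi(\Omega)=\chi(\Omega')$.*

Cover the sphere by $q$ balls of radius $s$, and put $\delta=\varepsilon s/(8q)$. By the coarea formula, we can enlarge them to balls $B_1,\dots,B_q$ of radii between $s$ and $2s$ such that
$$\sum_i\ell\big(\partial B_i\cap(\Omega\triangle\Omega')\big)\le\frac{2q\delta}s=\frac\varepsilon4 .$$
By Sard's theorem, we may also assume that all the curves involved are in general position and avoid $\mathcal P$.

Replace $\Omega$ by $\Omega'$ on the pieces $C_i=B_i\setminus\bigcup_{j<i}B_j$, one piece at a time. Do this in increasing order of the numbers
$$\ell(\partial\Omega'\cap C_i)-\ell(\partial\Omega\cap C_i).$$
Each partial sum of these numbers is then at most the larger of $0$ and their total. The new boundary created along the circles $\partial B_i$ lies in $\Omega\triangle\Omega'$. So every intermediate set has perimeter at most $1-\varepsilon/2$.

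Each intermediate set is regular, since at most three possible boundary edges meet at any point, and an even number of them occur. Step 1 applies to each replacement and proves the claim.

**Conclusion.** Subdivide the path finely in $L^1$. Approximate the resulting finitely many sets, in $L^1$ and in perimeter, by smooth regular sets, with consecutive boundaries transverse. Take the last approximation to be the complement of the first. By Step 2, all of them have the same value of $\chi$. This is a contradiction. ∎

**Proof of Theorem B.** Let $g$ be given by Proposition 6.4. A generating loop of integral one-cycles has the form $z_t=\partial f_t$, where $f_t$ is an $L^1$-continuous path of integer-valued functions from $0$ to $\pm1$. The sets $\{f_t\text{ is odd}\}$ form an $L^1$-continuous path from $\emptyset$ to $\mathbb S$, with perimeters at most $\operatorname{mass}(z_t)$. Similarly, a nontrivial loop of mod $2$ cycles lifts to a path from a set to its complement.

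By Proposition 6.5, the diastole and the first mod $2$ width of $g$ are both at least $1$. The area of $g$ is less than $A$, and $A>\frac9{10\pi}$ was arbitrary. ∎

## References

[AB] L. Ahlfors, L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960).

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[Ba] F. Balacheff, *A local optimal diastolic inequality on the two-sphere*, J. Topol. Anal. 2 (2010); arXiv:0811.0330.

[BS] F. Balacheff, S. Sabourau, *Diastolic and isoperimetric inequalities on surfaces*, Ann. Sci. Éc. Norm. Supér. 43 (2010).

[Beh] F. Behrend, *Über einige Affininvarianten konvexer Bereiche*, Math. Ann. 113 (1937).

[Ber] M. Berger, *Volume et rayon d'injectivité dans les variétés riemanniennes de dimension 3*, Osaka J. Math. 14 (1977).

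[CC] E. Calabi, J. Cao, *Simple closed geodesics on convex surfaces*, J. Differential Geom. 36 (1992).

[Cr] C. Croke, *Area and the length of the shortest closed geodesic*, J. Differential Geom. 27 (1988).

[DH] J. Dibble, J. A. Hoisington, *Area and antipodal distance in convex hypersurfaces*, arXiv:2604.02667.

[Gr] M. Grayson, *Shortening embedded curves*, Ann. of Math. 129 (1989).

[He] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).

[NR] A. Nabutovsky, R. Rotman, *The length of the shortest closed geodesic on a 2-dimensional sphere*, Int. Math. Res. Not. (2002).

[Po] Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.

[Pu] P. M. Pu, *Some inequalities in certain nonorientable Riemannian manifolds*, Pacific J. Math. 2 (1952).

[RS] N. Robertson, P. Seymour, *Graph minors X* and *Graph minors XI*, J. Combin. Theory Ser. B 52 (1991) and 60 (1994).

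[Ro] R. Rotman, *The length of a shortest closed geodesic and the area of a 2-dimensional sphere*, Proc. Amer. Math. Soc. 134 (2006).

[Sa1] S. Sabourau, *Filling radius and short closed geodesics of the 2-sphere*, Bull. Soc. Math. France 132 (2004).

[Sa2] S. Sabourau, *Local extremality of the Calabi–Croke sphere for the length of the shortest closed geodesic*, arXiv:0907.2223.

[ST] D. Spielman, S.-H. Teng, *Disk packings and planar separators*, Proc. 12th ACM Symposium on Computational Geometry (1996).
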